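\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\vP}{\vec{\Phi}}
\newcommand{\db}{\bar\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Exact Willmore Minmax Values for Immersed Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it For every prime power $q\ge2$, the space of immersions of $S^2$ into $\R^3$ carries a canonical torsion cohomology class of degree $2q-1$. We prove that the Willmore minmax value of this class is exactly $4\pi(q+1)$. The lower bound comes from a family of Cauchy--Riemann operators whose solutions have few zeros. The upper bound comes from branched covers of the round sphere desingularized by Enneper surfaces.}

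\medskip
\noindent{\bf Math. Class. 49Q10, 53A05, 53C42, 57R42, 58E05, 58J20}

\section{Introduction}

\subsection{The minmax values of the Willmore energy.}

Let $\Imm$ be the space of smooth immersions $\vP:S^2\to\R^3$, and let
\[
W(\vP)=\int_{S^2}H_{\vP}^2\ dvol_{g_{\vP}}
\]
be the Willmore energy. Bryant \cite{Br1} classified its critical points. Their energies are multiples of $4\pi$.

Rivi\`ere \cite{Ri} developed a minmax theory for $W$. He showed that the value $\inf\max W$ over a homotopy class of families of immersions is a sum of energies of possibly branched Willmore spheres, minus a multiple of $4\pi$. This does not say what the value is. Open Problems 6 and 7 of his paper ask for a study of the minmax problems attached to the higher topology of $\Imm$, and ask how far $W$ can serve as a Morse function on this space.

Subsequent work has addressed the quantization of these values \cite{MR}, index bounds for the minmax \cite{Mi}, and the indices of Bryant's spheres \cite{HKM}. The closest global result is due to M\"ader-Baumdicker and Seidel \cite{MS}, who determined the connected components of the sublevel sets of $W$ up to $12\pi$. Their lower bounds, like the bound $16\pi$ for the sphere eversion, come from the Li--Yau inequality \cite{LY} applied to a triple or quadruple point forced by topology \cite{MB}. To our knowledge, no minmax value for a class of higher degree has been computed in the literature, apart from the value $4\pi$ carried by rotations of the round sphere. We compute infinitely many of them.

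\subsection{The minmax classes.}

Write $S^2=\C\cup\{\infty\}$, and let $\vP_0$ be the inverse stereographic projection onto a unit sphere, translated so that $\vP_0(\infty)=0$. For $\vP\in\Imm$, the polar part of $d\vP\circ d\vP_0^{-1}$ at a point $x$ extends uniquely to a rotation $R_{\vP}(x)\in SO(3)$. The {\it framing} of $\vP$ is the lift
\[
F_{\vP}:S^2\to S^3,\qquad F_{\vP}(\infty)=1,
\]
of $R_{\vP}(\infty)^{-1}R_{\vP}$. By Smale's theorem \cite{Sm}, the map $\vP\mapsto(R_{\vP}(\infty),F_{\vP})$ is a weak homotopy equivalence from $\Imm$ to $SO(3)\times\Omega^2S^3$.

Recall that $H_*(\Omega S^3;\Z)=\Z[e]$ with $e$ of degree $2$. Let $e_k\in H^{2k}(\Omega S^3;\Z)$ be dual to $e^k$. Its loop suspension is a class
\[
\kappa_k\in H^{2k-1}(\Omega^2S^3;\Z),
\]
which we also regard as a class on $\Imm$. Loop suspension kills products, and $e_ae_{k-a}=\binom ka e_k$. Hence, for $k\ge2$, the class $\kappa_k$ vanishes unless $k$ is a power of a prime $p$, and in that case
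\begin{equation}\label{torsion}
p\,\kappa_k=0.
\end{equation}

A {\it family} is a continuous map $\vP:B\to\Imm$, $b\mapsto\vP_b$, defined on a finite complex $B$. For a prime power $q\ge2$ we set
\[
\beta_q:=\inf\Big\{\max_{b\in B}W(\vP_b)\ ;\ \vP:B\to\Imm\ \mbox{ with }\ \vP^*\kappa_q\neq0\Big\}.
\]
By smoothing, the same number is obtained with the $W^{2,4}$ immersions used in \cite{Ri}.

\subsection{The main result.}

\begin{Th}\label{main}{\bf [Willmore Minmax Values]}
Let $q\ge2$ be a power of a prime $p$. Then
\[
\beta_q=4\pi\,(q+1).
\]
More precisely:
\begin{itemize}
\item[i)] Every family on which $\kappa_q$ does not vanish contains an immersion with $W\ge4\pi(q+1)$.
\item[ii)] There are a finite complex $B_q$ and a homotopy class of maps $B_q\to\Imm$ on which $\kappa_q$ is nonzero modulo $p$, and which contains, for every $\varepsilon>0$, a family with $\max W<4\pi(q+1)+\varepsilon$.
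\end{itemize}
\end{Th}

The homotopy class in ii) is admissible in the sense of \cite{Ri}. Thus $12\pi$, $16\pi$, $20\pi$, $24\pi$, $32\pi$, $36\pi$, $40\pi$, $48\pi,\dots$ are all values of Rivi\`ere's minmax.

\begin{Rm}
The Pontryagin algebra $H_*(\Omega^2S^3;\Fp)$ has exactly one generator in degree $2q-1$ \cite{Co}. The class $\kappa_q$ is nonzero on it (lemma~\ref{discs}) and vanishes on products. So $4\pi(q+1)$ is the threshold at which this generator, modulo products, appears in the sublevel sets of $W$. For $p=2$ this covers every generator of degree greater than one.
\end{Rm}

The first corollary shows that the loss of compactness allowed in \cite{Ri} does occur.

\begin{Co}\label{co1}
The values $\beta_2=12\pi$ and $\beta_4=20\pi$ are not attained by any family of smooth immersions, and they are not energies of smooth Willmore spheres.
\end{Co}

The second concerns the first $p$-torsion in the homotopy groups of $\Imm$.

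\begin{Co}\label{co2}
Let $p$ be a prime, and let $\alpha:S^{2p-2}\to\Imm$ be a family whose framing has order $p$ in $\pi_{2p-2}(\Omega^2S^3)=\pi_{2p}(S^3)$. Then every extension of $\alpha$ to the Moore space $S^{2p-2}\cup_pD^{2p-1}$ contains an immersion with $W\ge4\pi(p+1)$.
\end{Co}

Our families are parametrized by finite complexes. We do not compute the minmax values of families parametrized by spheres, and we do not treat the eversion problem.

\medskip
\noindent{\bf Open Problem 1.} {\it Compute the minmax value of the class $\alpha$ itself, and those of the products of generators of $H_*(\Omega^2S^3;\Fp)$.}

\medskip
\noindent{\bf Open Problem 2.} {\it For odd $q$ there are smooth Willmore spheres of energy $4\pi(q+1)$. Is $\beta_q$ then attained?}

\subsection{The method.}

A conformal immersion gives a solution $w:S^2\to\Hq$ of an equation $\db w+Qjw=0$, where $4\int|Q|^2=W-4\pi$. If $W<4\pi(q+1)$, then every nonzero solution with potential $tQ$, $0\le t\le1$, has fewer than $q$ zeros. We would like to follow $w$ from $t=1$ to $t=0$, where it is constant. Such a contraction is incompatible with $\kappa_q\ne0$, by an Euler class computation on the space of divisors of degree $q$.

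The difficulty is that the dimension of the space of solutions jumps. At $t=1$ we remove the jumps by a perturbation, which exists because the Dirac operator of a surface in $\R^3$ is self-adjoint. For $t<1$ we keep the jumps and work on the whole projectivized kernel.

The two first order operators and the bound on the zeros belong to the quaternionic function theory of Ferus, Leschke, Pedit and Pinkall \cite{PP,FLPP}. Chern classes of index bundles were used to detect the homology of loop spaces by Atiyah--Jones \cite{AJ} and Cohen--Jones \cite{CJ}. Minmax problems for torsion classes were studied by Guth \cite{Gu} for the volume. For the upper bound we use the Schubert calculus of rational functions \cite{EH,Sc}, and Enneper bubbles of the kind that appear in Marque's work \cite{Ma}.

\section{The classes $\kappa_k$}

We use \v Cech cohomology with integer coefficients unless stated otherwise. For a finite complex $B$, let $\Sigma B_+$ be $B\times[0,1]$ with $B\times\{0,1\}$ collapsed to a point. Then $\tilde H^{2k}(\Sigma B_+)=H^{2k-1}(B)$, and products of classes of positive degree vanish on $\Sigma B_+$.

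For $F:B\to\Omega^2S^3$ we write $\kappa_k(F)=F^*\kappa_k$. Loop suspensions are primitive, and the pointwise product of $\Omega^2S^3$ is homotopic to the loop product. Therefore
\begin{equation}\label{add}
\kappa_k(FF')=\kappa_k(F)+\kappa_k(F').
\end{equation}

Identify $S^3$ with $SU(2)$. Take the trivial $\C^2$ bundle on $B\times[0,1]\times S^2$, with its standard trivialization at $0$ and the trivialization given by $F$ at $1$. It descends to a bundle $\cV_F$ on $\Sigma B_+\times S^2$. Since $F(\infty)=1$, Bott periodicity gives
\[
[\cV_F]=2+\xi_F\otimes(1-\cO(-1)),\qquad \xi_F\in\tilde K(\Sigma B_+).
\]
By \cite{At}, the index along $S^2$ of the $\db$ operator with coefficients in $\cV_F\otimes\cO(m)$ is
\begin{equation}\label{ind}
\mathrm{ind}\,\cV_F(m)=2(m+1)+\xi_F .
\end{equation}

\begin{Lm}\label{chern}
We have $c_k(\xi_F)=\pm\kappa_k(F)$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{chern}.}
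The tautological $SU(2)$ bundle on $\Omega^2BS^3\times S^2$ defines in the same way a class $\Xi$ on $\Omega^2BS^3\simeq\Omega S^3$. Up to sign, $\xi_F$ is the pull-back of $\Xi$ by the adjoint $\Sigma B_+\to\Omega S^3$ of $F$. So it suffices to show that $c_k(\Xi)=\pm e_k$.

The class $\Xi$ is additive for the loop product. On the bottom cell $S^2\subset\Omega S^3$ it generates $\tilde K(S^2)$, because the quaternionic Hopf bundle generates $\tilde K(S^4)$. Its total Chern class therefore pulls back under the product map $(S^2)^k\to\Omega S^3$ to $\prod_r(1\pm u_r)$, where $u_r$ is the generator of the $r$-th factor. This map represents $e^k$, so $\langle c_k(\Xi),e^k\rangle=\pm1$.\hfill$\Box$

\medskip

Let $\mathcal C_q$ be the space of subsets $Z\subset\C$ with $q$ elements. Let $\mathcal T_q$ be the torus bundle over $\mathcal C_q$ consisting of the pairs $(Z,c)$ with $c:Z\to S^1$. Let $(\gamma_c)_{c\in S^1}$ be a loop of maps $\C\to S^3$, equal to $1$ outside a fixed disc, with $\gamma_1\equiv1$, which generates $\pi_1(\Omega^2S^3)=\Z$. On a compact subset of $\mathcal T_q$, and for small $\delta>0$, put
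\begin{equation}\label{may}
\Gamma(Z,c):=\prod_{z\in Z}\gamma_{c(z)}\Big(\frac{\cdot-z}{\delta}\Big)\in\Omega^2S^3 .
\end{equation}
The factors have disjoint supports, and the homotopy class does not depend on $\delta$.

\begin{Lm}\label{discs}
If $q=p^\ell$, there is a class $y\in H_{2q-1}(\mathcal T_q;\Fp)$ with $\langle\kappa_q,\Gamma_*y\rangle\ne0$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{discs}.}
We use the top Dyer--Lashof operation of double loop spaces \cite[\S1]{Co}. It is defined by the action of configurations of $p$ little discs. It sends a mod $p$ class of odd degree $d$ to a class of degree $pd+p-1$. Under the homology suspension it becomes, up to sign, the $p$-th power.

Apply it $\ell$ times to the class of $\gamma$. By composition of little discs, the result is of the form $\Gamma_*y$. The class of $\gamma$ suspends to $\pm e$, so $\Gamma_*y$ suspends to $\pm e^q$.\hfill$\Box$

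\section{Conformal immersions and first order operators}

We identify $\R^3$ with $\mathrm{Im}\,\Hq$ and write $\Hq=\C\oplus\C j$. In the operator $\db=\frac12(\partial_x+i\partial_y)$ the unit $i$ acts on the left. Left multiplication identifies $\Hq$ with $\C^2$.

A conformal immersion of $S^2$ can be written on $\C$ as
\[
d\vP=\varphi\,dz\,j\,\bar\varphi=\varphi\,dz\,\psi,\qquad\psi:=j\bar\varphi,
\]
with $\varphi:\C\to\Hq\setminus\{0\}$ unique up to sign. In another coordinate $z'$, the function $\varphi$ is replaced by $\varphi\sqrt{dz/dz'}$. Thus, for $h:S^2\to\Hq$, the function $w=\varphi^{-1}h$ is a section of $\cO(1)\otimes_\C\Hq$. Likewise, one-forms $\varphi\,dz\,\chi$ on $S^2$ correspond to sections $\chi$ of $\mathbb S:=\cO(-1)\otimes_\C\Hq$, and $\psi$ is such a section. Put $D:=ij\,\db$.

\begin{Lm}\label{structure}
There are a real function $U$ and a complex function $Q$ such that, for all $h=\varphi w$ and all $\chi$,
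\begin{align}
\varphi^{-1}dh&\equiv d\bar z\,(\db w+Qjw)\quad\mbox{modulo }dz\,\Hq,\label{CR}\\
d(\varphi\,dz\,\chi)&=-2\,\bar\psi\,(D\chi+U\chi)\ dx\wedge dy.\label{Dirac}
\end{align}
The form $Q\,d\bar z$ is bounded on $S^2$, and
\begin{equation}\label{energy}
4\int_\C|Q|^2\,dx\,dy=W(\vP)-4\pi .
\end{equation}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{structure}.}
Write $\varphi^{-1}d\varphi=a_1dz+a_2d\bar z+(b_1dz+Q\,d\bar z)j$ with complex coefficients. Then
\[
0=d(\varphi\,dz\,j\bar\varphi)=-\varphi\,dz\wedge d\bar z\,(2a_2j+b_1+\bar b_1)\,\bar\varphi .
\]
So $a_2=0$ and $b_1=iU$ with $U$ real. Formulas (\ref{CR}) and (\ref{Dirac}) follow from the Leibniz rule and $dz\wedge d\bar z=-2i\,dx\wedge dy$.

The unit normal is $\vec n=\varphi\,i\,\varphi^{-1}$, and
\[
d\vec n=\varphi\,(2U\,dz-2iQ\,d\bar z)\,j\,\varphi^{-1},\qquad d\vP=|\varphi|^2\,\varphi\,dz\,j\,\varphi^{-1}.
\]
Hence $(H^2-K)\,dvol_{g_{\vP}}=4|Q|^2dx\,dy$. This gives the bound on $Q\,d\bar z$ and, by Gauss--Bonnet, (\ref{energy}).\hfill$\Box$

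\medskip

Let $\varphi_0,\psi_0$ correspond to $\vP_0$, and set $\rho=|\varphi_0|^2$. Up to a constant factor, $\rho^{-1}D$ is the Dirac operator of the round sphere. The operator $\rho^{-1}(D+U)$ commutes with right multiplication by $\Hq$, and it is self-adjoint for the $\Hq$-valued product
\[
\langle\chi,\chi'\rangle=\int_\C\bar\chi\,\chi'\,\rho\ dx\,dy .
\]
By (\ref{Dirac}), $\psi$ lies in its kernel.

We shall use the following standard fact. If $A$ is an $L^4$ form of type $(0,1)$ with values in the complex $2\times2$ matrices, then $\db-A$ defines a holomorphic structure on $S^2\times\C^2$. Local holomorphic frames of class $W^{1,4}$ are obtained on small discs by a Neumann series, and they depend continuously on $A\in L^4$. If $w\not\equiv0$ is a continuous map to $\C^2$ with $|\db w|\le C|w|$ in the round metric, then $w$ is holomorphic for
\begin{equation}\label{A}
A_w:=\frac{\db w\ w^*}{|w|^2}.
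\end{equation}
In particular $w$ has finitely many zeros, each with a positive multiplicity.

\begin{Lm}\label{zeros}
Let $Q\,d\bar z$ be bounded on $S^2$, and let $w:S^2\to\Hq$ be a nonzero continuous solution of $\db w+Qjw=0$. Then the number $n$ of zeros of $w$, counted with multiplicity, satisfies $\pi n\le\int_\C|Q|^2$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{zeros}.}
In local holomorphic frames one sees that $[w]$ extends to a $W^{1,4}$ map from $S^2$ to $\C P^1$. The pull-back of the tautological bundle has the section $w$, with $n$ zeros, so this map has degree $-n$. Let $\pi^\perp$ be the projection orthogonal to $\C w$. The Fubini--Study form of total area $\pi$ gives
\[
-\pi n=\int_\C\frac{|\pi^\perp\partial w|^2-|\pi^\perp\db w|^2}{|w|^2}\ dx\,dy\ \ge\ -\int_\C|Q|^2\,dx\,dy .
\]
\hfill$\Box$

\section{A family of Fredholm operators}\label{sec-fred}

In this section $(\vP_b)_{b\in B}$ is a family of conformal immersions with the same $1$-jet at $\infty$ as $\vP_0$. We can then write
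\[
\varphi_b=G_b\,\varphi_0,\qquad G_b:S^2\to\Hq\setminus\{0\},\qquad G_b(\infty)=1,
\]
with $G_b$ continuous in $b$. We have $F_{\vP_b}=G_b/|G_b|$ and $\bar\psi_b=G_b\bar\psi_0$. Let $U_b,Q_b$ be given by lemma~\ref{structure}. For $\vP_0$ the function $Q$ vanishes.

\subsection{The operators and their kernels.}

We use the following spaces of $\Hq$-valued objects on $S^2$:
\begin{itemize}
\item $\Lambda^0$, the $W^{3,2}$ functions which vanish at $\infty$;
\item $\Lambda^1$, the $W^{2,2}$ one-forms, and $\Lambda^2$, the $W^{1,2}$ two-forms;
\item $\mathcal S$, the $W^{2,2}$ sections of $\mathbb S$.
\end{itemize}
They are complex Hilbert spaces for the multiplication {\it on the right}. For $\chi\in\mathcal S$ define $a_b(\chi),a_\infty(\chi)\in\Hq$ and $\chi^\perp$ by
\[
\chi=\psi_b\,a_b(\chi)+\chi^\perp,\qquad\langle\psi_b,\chi^\perp\rangle=0,\qquad\chi(\infty)=\psi_0(\infty)\,a_\infty(\chi).
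\]
The two functionals $a_b$ and $a_\infty$ agree on $\psi_b\Hq$.

The two-form $\bar\psi_b\,\rho\,\chi^\perp i\ dx\wedge dy$ has integral zero. So there is a unique coexact one-form $P_b\chi$, for the round metric, such that
\[
d(P_b\chi)=-2\,\bar\psi_b\,\rho\,\chi^\perp i\ dx\wedge dy .
\]
The operator $P_b:\mathcal S\to\Lambda^1$ is compact and complex linear. We define $T_{b,t}:\Lambda^0\oplus\mathcal S\to\Lambda^1$ by
\[
T_{b,t}(h,\chi):=\left\{\begin{array}{ll}
dh+t\,G_b^{-1}dG_b\,h-\varphi_0\,dz\,\chi&\mbox{ for }0\le t\le1,\\[2mm]
T_{b,1}(h,\chi)-(t-1)\,G_b^{-1}P_b\chi&\mbox{ for }1\le t\le3 .
\end{array}\right.
\]
The operator $T_0=T_{b,0}$ does not depend on $b$, and $T_{b,t}-T_0$ is compact.

\begin{Lm}\label{kernels}
The operators $T_{b,t}$ are Fredholm of complex index $2$.
\begin{itemize}
\item[i)] For $t\le1$, a nonzero element $(h,\chi)$ of the kernel gives a nonzero continuous map $w=\varphi_0^{-1}h:S^2\to\Hq$ which solves $\db w+tQ_bjw=0$.
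\item[ii)] $T_0$ is onto, with kernel $(\vP_0,\psi_0)\,\Hq$.
\item[iii)] For $t>1$, $T_{b,t}$ is onto, with kernel $(G_b^{-1}\vP_b,\psi_b)\,\Hq$.
\end{itemize}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{kernels}.}
Let $t\le1$, and decompose $\varphi_0^{-1}T_{b,t}(h,\chi)$ along $dz\,\Hq$ and $d\bar z\,\Hq$. The first component can be prescribed by a unique choice of $\chi$. The second is affine in $t$. By (\ref{CR}) it equals $\db w$ at $t=0$. It equals $\db w+Q_bjw$ at $t=1$, because $w=\varphi_b^{-1}(G_bh)$. So it is $\db w+tQ_bjw$.

Elements of the kernel are therefore smooth. As a section of $\cO(1)\otimes\Hq$, $w$ vanishes at $\infty$, and so does its $\db$ derivative, by the equation. Hence $w$ is a continuous, and in fact Lipschitz, function on $S^2$. This proves i). At $t=0$ we have the standard $\db$ operator on the sections of $\cO(1)\otimes\Hq$ which vanish at $\infty$. It is onto, with kernel of complex dimension $2$. This gives ii) and the index.

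Now let $t>1$ and $T_{b,t}(h,\chi)=0$. Then
\[
d(G_bh)=\varphi_b\,dz\,\chi+(t-1)P_b\chi .
\]
Applying $d$ and using (\ref{Dirac}) gives
\[
\rho^{-1}(D+U_b)\chi+(t-1)\,\chi^\perp i=0 .
\]
Take the product with $\chi$. The first term contributes a real number, and the second contributes $(t-1)\|\chi^\perp\|^2\,i$. Thus $\chi^\perp=0$. It follows that $\chi=\psi_ba$ and $G_bh=\vP_ba$ for some $a\in\Hq$. Conversely, these pairs lie in the kernel. Since the index is $2$, the operator is onto.\hfill$\Box$

\subsection{The vanishing of the index class.}

By lemma~\ref{kernels}, the operators
\[
\hat T_{b,t}:=(T_{b,t},a_\infty):\ \Lambda^0\oplus\mathcal S\longrightarrow\Lambda^1\oplus\Hq
\]
have index zero, and they are invertible for $t=0$ and $t=3$. They define an index class $\zeta\in\tilde K(\Sigma B_+)$.

\begin{Lm}\label{zeta}
We have $\zeta=0$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{zeta}.}
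Consider families $(L_b)$ of isomorphisms which are compact perturbations of one fixed isomorphism $L$. The path $(1-t)L+tL_b$ has an index class $[L_b]\in\tilde K(\Sigma B_+)$. This class is invariant under homotopies of such families, is additive under composition, and is zero if $L_b=L$. We have $\zeta=[\hat T_{b,3}]=[\hat T_{b,2}]$. In $\hat T_{b,2}$ we may replace $a_\infty$ by $a_b$, by linear interpolation, since they agree on the kernel of $T_{b,2}$.

Let $R:\Lambda^1\to\Lambda^0$ be such that $dR\theta$ is the exact part of $\theta$. For a smooth positive two-form $\mu$, the operator
\[
\Psi^\mu:\Lambda^1\oplus\Hq\to\Lambda^0\oplus\Lambda^2,\qquad\Psi^\mu(\theta,a)=(R\theta,\ d\theta+\mu\,a\,i),
\]
is an isomorphism by Hodge theory. Let $\mu_b=2\rho|\psi_b|^2dx\wedge dy$ and $\Psi_b=G_b^{-1}\Psi^{\mu_b}G_b$, where $G_b$ acts by left multiplication on forms and trivially on the summand $\Hq$. Since $R$ has order $-1$, $\Psi_b$ is a compact perturbation of a fixed $\Psi^\mu$. By (\ref{Dirac}),
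\[
\Psi_b\circ(T_{b,2},a_b)\,(h,\chi)=\Big(h+N_b\chi,\ \ 2\,\bar\psi_0\,\big[(D+U_b)\chi+\rho\,\chi\,i\big]\,dx\wedge dy\Big)
\]
for some operator $N_b$. By self-adjointness, $\chi\mapsto(D+U)\chi+\rho\chi i$ is invertible for every real potential $U$. So we can deform $N_b$ and $U_b$ linearly to their values for $\vP_0$, and we obtain $\zeta=-[\Psi_b]$.

Finally, deform $\mu_b$ linearly to a fixed $\mu$. The class $[G_b^{-1}\Psi^\mu G_b]$ is the index of $\Psi^\mu$ with coefficients in the bundle $\cV$ obtained by clutching with $G_b$. We have $R=\Delta^{-1}d^*$ up to an operator of finite rank, and $\cV$ is trivial over $\infty$. Modulo trivial bundles, this index is therefore the index of the de Rham operator $(d^*,d)$ on one-forms with coefficients in $\cV$ (see \cite{AS}). That operator is the direct sum of $\db$ on $\cV(-2)$ and of the adjoint of $\db$ on $\cV$. By (\ref{ind}) its index is $(-2+\xi)-(2+\xi)$, where $\xi$ is the class attached to $\cV$. This is trivial, so $\zeta=0$.\hfill$\Box$

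\section{The lower bound}

\begin{Th}\label{lower}
Let $k\ge2$, and let $\vP:B\to\Imm$ be a family with $\max W<4\pi(k+1)$. Then
\[
\binom{2k-2}{k}\ \vP^*\kappa_k=0\quad\mbox{ in }H^{2k-1}(B;\Z).
\]
\end{Th}

\noindent{\bf Proof of theorem~\ref{lower}.}

\noindent{\bf Step 1.} {\it Normalization.}
The normalized solution of the Beltrami equation depends continuously on its coefficient in the $C^\infty$ topology \cite{ES}. Scaling the Beltrami coefficient of $g_{\vP_b}$ gives a homotopy, through reparametrizations, to a family of conformal immersions. We then compose with similarities of $\R^3$ so as to fix the $1$-jet at $\infty$, which does not change the framing. So we may assume that we are in the setting of section~\ref{sec-fred}. We write $F_b=F_{\vP_b}$.

\medskip
\noindent{\bf Step 2.} {\it The projectivized kernel.}
Choose a complex subspace $\mathcal F\subset\Lambda^1$ of finite dimension $n$ such that $\mathcal F+T_{b,t}(\ker a_\infty)=\Lambda^1$ for all $(b,t)$. The spaces
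\[
V_{b,t}:=\{(h,\chi)\ ;\ T_{b,t}(h,\chi)\in\mathcal F,\ \ a_\infty(\chi)\in\C\}
\]
form a complex vector bundle of rank $n+1$ over $B\times[0,3]$. For $t=0$ and $t=3$ it is identified with $\mathcal F\oplus\C$ by $\hat T_{b,t}$. Hence it descends to a bundle $V$ over $\Sigma B_+$, and $[V]=n+1+\zeta$.

Let $\lambda$ be the tautological bundle over $\mathbb P(V)$, and let $u=c_1(\lambda^*)$. By lemma~\ref{zeta} we have $c(V)=1$. So $H^*(\mathbb P(V))$ is a free $H^*(\Sigma B_+)$-module on $1,u,\dots,u^n$, and
\begin{equation}\label{un}
u^{n+1}=0 .
\end{equation}

The operators $T_{b,t}$ define a section of $\mathrm{Hom}(\lambda,\mathcal F)$, a bundle with Euler class $u^n$. Its zero set $X\subset\mathbb P(V)$ is the compact space of lines contained in the kernels. A class which vanishes on $X$ vanishes on a neighborhood of $X$, while $u^n$ vanishes on the complement of $X$. Therefore
\begin{equation}\label{LS}
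A\in H^*(\mathbb P(V))\ \mbox{ and }\ A|_X=0\qquad\Longrightarrow\qquad A\,u^n=0 .
\end{equation}

\medskip
\noindent{\bf Step 3.} {\it Holomorphic bundles parametrized by $X$.}
To each nonzero vector of $V_{b,t}\cap\ker T_{b,t}$ we attach a map $w:S^2\to\Hq$ and a holomorphic structure on $S^2\times\Hq$ for which $w$ is holomorphic. Here $\Hq=\C^2$ has its left complex structure.

For $t\le1$ we take $w$ from lemma~\ref{kernels}, with the structure $\db-A_w$. By (\ref{energy}) and lemma~\ref{zeros},
\[
4\pi\cdot\#\{\mbox{zeros of }w\}\le t^2\,(W(\vP_b)-4\pi)<4\pi k .
\]

For $t>1$ the vector is $(G_b^{-1}\vP_b,\psi_b)\,a$ with $a\in\C^*$. Let $\tau=(1+|z|^2)^{-1}$, regarded as a real quaternion. For $1<t\le2$ we take
\[
w=\varphi_b^{-1}\,(\vP_b+s\tau)\,a,\qquad s=t-1,
\]
again with $\db-A_w$. Since $\vP_b$ is imaginary, $w$ has no zero in $\C$. At $\infty$ it takes the value $w_\infty a$, where $w_\infty$ is the nonzero constant $\varphi_0^{-1}\vP_0$. By (\ref{CR}),
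\[
\frac{|\db w|}{|w|}\le|Q_b|+\frac{s\,|d\tau|}{(|\vP_b|^2+s^2\tau^2)^{1/2}} .
\]
In the round metric the right hand side is bounded uniformly in $b$ and $s$. Away from $\infty$ this is because $\tau$ is bounded below, and near $\infty$ it is because $|d\tau|\le C|\vP_b|$. As $s\to0$, the map $w$ converges to the one attached at $t=1$.

For $2\le t\le3$ we keep $w$ as at $t=2$. Right multiplication by $w$ is then a complex linear trivialization of $S^2\times\Hq$ which sends $1$ to $w$. We interpolate linearly between $\db-A_w$ and the structure for which this trivialization is holomorphic. The section $w$ remains holomorphic throughout.

These data depend continuously on the vector. Indeed $w$ is continuous in $C^0$, by elliptic regularity. The forms $A_w$ are uniformly bounded and depend continuously on the parameters at every point of $\C$ where $w\ne0$, so they are continuous in $L^4$. The data are also equivariant for right multiplication by $\C^*$, which acts complex linearly on $\Hq=\C\oplus\C j$. At $t=0$, where $w$ is constant, and at $t=3$, right multiplication by $w$ identifies the bundle and its section with $(\cO^2,1)$.

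We thus obtain a bundle $\cV$ on $X\times S^2$, holomorphic along $S^2$, with a holomorphic section which has {\it fewer than $k$ zeros on every fiber}.

Let us identify $\cV$ topologically. At $t=3$ and for $a=1$, linear interpolation between $\vP_b$ and $\vP_0$ deforms $w$ into
\[
\varphi_b^{-1}(\vP_0+\tau)=\big(\varphi_0^{-1}G_b^{-1}\varphi_0\big)\cdot\varphi_0^{-1}(\vP_0+\tau).
\]
This deformation is through nowhere vanishing maps with the value $w_\infty$ at $\infty$. The last factor does not depend on $b$ and is homotopic to a constant. The conjugation by $\varphi_0$ can be removed by deforming $\varphi_0$ to a constant on $\C$; this is continuous at $\infty$ because $G_b(\infty)=1$. So the trivialization at $t=3$ differs from the constant one by a family homotopic to $F_b^{\pm1}$. Consequently
\begin{equation}\label{V}
[\cV]=E+\xi\otimes(1-\cO(-1)),\qquad E\cong\lambda\oplus\lambda^*,\qquad c_k(\xi)=\pm\vP^*\kappa_k,
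\end{equation}
where $\xi$ is pulled back from $\Sigma B_+$. The last equality is lemma~\ref{chern}.

\medskip
\noindent{\bf Step 4.} {\it The Euler class.}
Let $\C P^k$ be the space of effective divisors $Z$ of degree $k$ on $S^2$. Let $\mathcal L$ be its tautological bundle and $\eta=c_1(\mathcal L^*)$. The spaces $H^0(S^2,\cV_x\otimes\cO_Z)$ form a vector bundle $\cV^{[k]}$ of rank $2k$ over $X\times\C P^k$. Our section of $\cV$ restricts to a section of $\cV^{[k]}$. By step 3 this section has no zero, so
\begin{equation}\label{euler}
c_{2k}(\cV^{[k]})=0 .
\end{equation}

The exact sequence $0\to\cV(-k)\otimes\mathcal L\to\cV\to\cV\otimes\cO_Z\to0$ gives
\[
[\cV^{[k]}]=\mathrm{ind}\,\cV-\mathrm{ind}\,\cV(-k)\otimes\mathcal L .
\]
(For $\cV(N)$ with $N$ large in place of $\cV$, this comes from an exact sequence of bundles of holomorphic sections. One descends to $N=0$ using $0\to\cV(N)\to\cV(N+1)^2\to\cV(N+2)\to0$.) By (\ref{V}) we have $\mathrm{ind}\,\cV(m)=(m+1)E+\xi$. Hence
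\[
[\cV^{[k]}]=E\otimes\big(1+(k-1)\mathcal L\big)+\xi\otimes(1-\mathcal L).
\]
The class $\xi$ has rank zero, and products of its Chern classes vanish. Therefore
\[
c(\cV^{[k]})=(1-u^2)\,\big((1-\eta)^2-u^2\big)^{k-1}\Big[1+\sum_{r\ge1}c_r(\xi)\,\big(1-(1-\eta)^{-r}\big)\Big].
\]
The right hand side makes sense on $\mathbb P(V)\times\C P^k$. Let $A\in H^{2k}(\mathbb P(V))$ be the coefficient of $\eta^k$ in its component of degree $4k$. Modulo multiples of $u$, the class $A$ is $c_k(\xi)$ times the coefficient of $\eta^k$ in $(1-\eta)^{2k-2}-(1-\eta)^{k-2}$. Thus
\[
A=(-1)^k\binom{2k-2}{k}\,c_k(\xi)+u\,A'
\]
for some class $A'$. By (\ref{euler}), $A$ vanishes on $X$. Then (\ref{LS}) and (\ref{un}) give
\[
\binom{2k-2}{k}\,c_k(\xi)\,u^n=0 .
\]
Since $u^n$ belongs to a basis of $H^*(\mathbb P(V))$ over $H^*(\Sigma B_+)$, the theorem follows from (\ref{V}).\hfill$\Box$

\section{The upper bound}

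In this section $q\ge2$ is a power of the prime $p$.

\subsection{Branched covers with prescribed critical points.}

\begin{Lm}\label{hurwitz}
There are a connected complex manifold $M$ of dimension $q$, a proper holomorphic map $Z:M\to\mathcal C_q$ of degree prime to $p$, and a continuous family $(r_m)_{m\in M}$ of rational maps of degree $q+1$, with the following property. The map $r_m$ has local degree $3$ at each point of $Z(m)$ and has no other critical point on $S^2$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{hurwitz}.}
Let $\mathrm{Gr}$ be the Grassmannian of planes in the space of polynomials of degree at most $q+1$. It has dimension $2q$. For $z\in\C$, the planes containing a nonzero polynomial which vanishes to order at least $3$ at $z$ form a Schubert variety $\Omega(z)$ of class $\sigma_2$.

The Wronskian of a plane is a nonzero polynomial of degree at most $2q$. If the vanishing orders of the plane at $z$ are $a<b$, then the Wronskian vanishes to order $a+b-1$ there. Let $Z\in\mathcal C_q$, and take a plane in $\bigcap_{z\in Z}\Omega(z)$. Its Wronskian must be a multiple of $\prod_{z'\in Z}(z-z')^2$. The orders are $(0,3)$ at the points of $Z$ and $(0,1)$ at all other points, including $\infty$. The plane therefore defines a rational map of the required type, which is unique once we impose $r(z)=z+O(1/z)$ at $\infty$.

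The Wronskian is a linear projection of the Pl\"ucker embedding without base points, so it is a finite map. Hence all these intersections are finite. As $Z$ varies, they form an effective analytic cycle of dimension $q$ in $\mathcal C_q\times\mathrm{Gr}$. This cycle is proper over $\mathcal C_q$, and its degree is the Schubert number $\sigma_2^q$.

By Pieri's rule, $\sigma_2^q$ is the multiplicity of the trivial representation of $SL_2$ in $(\mathrm{Sym}^2\C^2)^{\otimes q}$. This is the coefficient of $x^0$ minus the coefficient of $x^2$ in
\[
(x^2+1+x^{-2})^q\equiv x^{2q}+1+x^{-2q}\pmod p .
\]
So $\sigma_2^q\equiv1\pmod p$, and some irreducible component of the cycle has degree prime to $p$. We take for $M$ a resolution of its singularities.\hfill$\Box$

\subsection{The Enneper bubbles.}

Fix a smooth function $\vartheta$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $c\in S^1$, $v\in\C$ and large $L$, put
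\[
\vec E_c(v):=\frac{v^3}{3}\,j+\vartheta\Big(\frac{|v|}{L}\Big)\,\Big[c^2\,\bar v\,j+\mathrm{Im}(\bar c\,v^2)\,i\Big].
\]
On $|v|\le L$ we have $d\vec E_c=(v+cj)\,dv\,j\,\overline{(v+cj)}$, and $\vec E_c$ is Enneper's minimal surface. On $L\le|v|\le2L$, after rescaling the domain by $L$ and the target by $L^3$, it is $O(1/L)$ close in $C^2$ to the flat map $v^3j/3$. So $\vec E_c$ is an immersion for $L\ge L_0$, and $\int H^2=O(L^{-2})$. Large circles have total geodesic curvature $6\pi$, so $\int K=-4\pi$. Thus
\begin{equation}\label{enneper}
\int_\C(H^2-K)\ dvol_{g_{\vec E_c}}=4\pi+O(L^{-2}).
\end{equation}

The {\it frame} of an immersion of $\C$ is the rotation field which sends $(j,ij)$ to the polar part of its differential. The frame of $\vec E_c$ lifts to a map $\phi_c:\C\to S^3$. This map equals $(v+cj)/|v+cj|$ for $|v|\le L$. It is $O(1/L)$ close to $v/|v|$ for $|v|\ge L$, and equal to $v/|v|$ for $|v|\ge2L$.

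\begin{Lm}\label{generator}
The loop $\gamma_c:=\phi_1^{-1}\phi_c$ generates $\pi_1(\Omega^2S^3)$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{generator}.}
In $\{|v|\le2L\}\times S^1$, collapse each circle $\{v\}\times S^1$ with $|v|=2L$ to a point. The result is a $3$-sphere, on which $\phi_c(v)$ and $\phi_1(v)$ are well defined. The first map takes the value $j$ only at $(v,c)=(0,1)$, where it is regular, so it has degree $\pm1$. The second factors through a disc, so it has degree $0$. Hence $\gamma_c(v)$ has degree $\pm1$. It factors through the collapse of this $3$-sphere onto $S^2\wedge S^1$, which has degree one.\hfill$\Box$

\subsection{The almost optimal families.}

\begin{Th}\label{upper}
Statement ii) of theorem~\ref{main} holds.
\end{Th}

\noindent{\bf Proof of theorem~\ref{upper}.}

\noindent{\bf Step 1.} {\it The parameter space.}
Let $\mathcal T_M$ be the pull-back of the torus bundle $\mathcal T_q$ to $M$. The map $\mathcal T_M\to\mathcal T_q$ is a proper map between manifolds of the same dimension. It is compatible with their orientation sheaves, and its degree is prime to $p$. By Poincar\'e duality it is onto in homology modulo $p$. We lift the class $y$ of lemma~\ref{discs}, and we choose a finite complex $B'\subset\mathcal T_M$ which carries the lift. Its points are pairs $(m,c)$ with $c:Z(m)\to S^1$. For the loop $\gamma$ of lemma~\ref{generator} we then have
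\begin{equation}\label{nonzero}
\kappa_q(\Gamma)\ne0\quad\mbox{ in }H^{2q-1}(B';\Fp).
\end{equation}

\medskip
\noindent{\bf Step 2.} {\it The immersions.}
Let $\vec S:S^2\to\R^3$ be the inverse stereographic projection onto the unit sphere centered at $0$. Let $\mathcal M$ be an orientation preserving M\"obius transformation of $\R^3\cup\{\infty\}$ with $\mathcal M(vj)=\vec S(v)$.

Near a point $z_0\in Z(m)$ we can write
\[
\vec S\circ r_m=O\,\mathcal M(\nu\,v^3j/3),
\]
where $O\in SO(3)$, $\nu>0$, and $v=z-z_0+O(|z-z_0|^2)$ is a holomorphic coordinate. The data $(O,\nu,v)$ are unique, and they depend continuously on $(m,z_0)$. If $L\delta$ is small, uniformly over $B'$, the $q$ discs $\{|v|\le3L\delta\}$ are disjoint. On each of them we replace $\vec S\circ r_m$ by
\[
O\,\mathcal M\big(\nu\,\delta^3\,\vec E_{c(z_0)}(v/\delta)\big).
\]
The two maps agree for $|v|\ge2L\delta$. This defines a continuous family of smooth immersions $\vP_{m,c}$. Its homotopy class does not depend on $L\ge L_0$ or on the small number $L\delta$.

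The density $(H^2-K)\,dvol$ is M\"obius invariant, and it vanishes outside the discs. By Gauss--Bonnet and (\ref{enneper}),
\begin{equation}\label{W}
W(\vP_{m,c})=4\pi+q\,\big(4\pi+O(L^{-2})\big).
\end{equation}
All of this applies also to $\vP_{m,1}$, obtained by setting all the phases equal to $1$.

\medskip
\noindent{\bf Step 3.} {\it The framing.}
Let $f_{m,c}$ and $f_0:\C\to SO(3)$ be the frames of $\vP_{m,c}$ and $\vP_0$. Then
\[
R_{\vP_{m,c}}=R_{\vP_{m,1}}\cdot f_0\,\big(f_{m,1}^{-1}f_{m,c}\big)\,f_0^{-1}.
\]
The factor $f_{m,1}^{-1}f_{m,c}$ is the identity outside the $q$ discs. We remove the conjugation by deforming $f_0$ to a constant on $\C$.

Fix $L$ and let $\delta\to0$. On the disc around $z_0$, the differential of $\mathcal M$ becomes constant and $dv/dz$ tends to $1$. The constant rotations cancel in $f_{m,1}^{-1}f_{m,c}$. So this map is uniformly close to the rotation defined by $\gamma_{c(z_0)}((z-z_0)/\delta)$.

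It follows that $F_{\vP_{m,c}}$ is homotopic over $B'$ to $F_{\vP_{m,1}}\cdot\Gamma(Z(m),c)$. By (\ref{add}),
\[
\kappa_q(F_{\vP_{m,c}})=\kappa_q(F_{\vP_{m,1}})+\kappa_q(\Gamma).
\]
By (\ref{nonzero}), $\kappa_q$ is nonzero modulo $p$ on at least one of the two families $\vP_{m,c}$ and $\vP_{m,1}$ parametrized by $B_q:=B'$. We choose that family and let $L\to\infty$ in (\ref{W}).\hfill$\Box$

\section{Proofs of the main results}

\noindent{\bf Proof of theorem~\ref{main}.}
Since $q$ is a power of $p$,
\[
(1+x)^{2q-2}\equiv(1+x^q)(1+x)^{q-2}\pmod p,
\]
and so $\binom{2q-2}{q}\equiv1\pmod p$. Together with (\ref{torsion}), theorem~\ref{lower} shows that $\kappa_q$ vanishes on every family with $\max W<4\pi(q+1)$. This is i). Statement ii) is theorem~\ref{upper}, and the two statements give $\beta_q=4\pi(q+1)$.\hfill$\Box$

\medskip
\noindent{\bf Proof of corollary~\ref{co1}.}
Bryant proved that no smooth Willmore sphere in $\R^3$ has energy $12\pi$ or $20\pi$ \cite{Br1,Br2}. Suppose that a family on which $\kappa_q\ne0$ has $\max W=\beta_q$, with $q=2$ or $q=4$. No member of maximal energy is a critical point. A partition of unity on $B$ then gives smooth variations $\vec w_b$, continuous in $b$, with $dW(\vP_b)\cdot\vec w_b<0$ on the compact set where the energy is maximal. For small $s>0$, the homotopic family $\vP_b+s\vec w_b$ has $\max W<\beta_q$. This is a contradiction.\hfill$\Box$

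\medskip
\noindent{\bf Proof of corollary~\ref{co2}.}
The space $\Omega^2S^3$ is homotopy equivalent to the product of $S^1$ and its universal cover. By Serre's computation of the first $p$-torsion of $\pi_*(S^3)$, this cover is $(2p-3)$-connected at the prime $p$. Moreover the $p$-primary part of $H_{2p-2}(\Omega^2S^3;\Z)$ is $\Z/p$, generated by the Hurewicz image of the framing of $\alpha$.

By theorem~\ref{main} and (\ref{torsion}), $\kappa_p$ has order $p$. It is therefore a nonzero element of $\mathrm{Ext}(H_{2p-2}(\Omega^2S^3;\Z),\Z)$ supported on this $p$-primary part. Any extension of $\alpha$ maps the group $H_{2p-2}=\Z/p$ of the Moore space isomorphically onto that part. So $\kappa_p$ does not vanish on the extension, and theorem~\ref{main} applies.\hfill$\Box$

\end{document}
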